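\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\def\R{\mathbb R}
\def\D{\mathbb D}
\def\V{\mathbb V}
\def\PP{\mathbb P}
\def\ir{\mathrm i}
\def\rd{\,\mathrm d}
\def\pa{\partial}
\def\na{\nabla}
\def\la{\lambda}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\fm{\mathfrak m}
\def\les{\lesssim}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\vv}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Stability of pipe Poiseuille flow]{Sharp linear stability and a transition threshold bound for pipe Poiseuille flow}
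\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study pipe Poiseuille flow at high Reynolds number $Re$, with no-slip walls and general three-dimensional perturbations. We find the exact spectral bound of the linearized operator, and prove that its transient growth and resolvent norm have the exact orders $Re$ and $Re^2$. For any fixed axial period, we then prove nonlinear asymptotic stability for perturbations of size $cRe^{-4/3}$ in $H^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Laminar flow in a circular pipe becomes turbulent in experiments, although no unstable eigenvalue has been found. The usual explanation is that the linearized operator is far from normal \cite{TTRD}, so that its spectrum says little about the size of admissible perturbations. Computations show an amplification of order $Re$ and a resolvent norm of order $Re^2$ \cite{MT}. \AA s\'en and Kreiss \cite{AK} proved resolvent bounds in part of the parameter range.

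The corresponding nonlinear question is the {\bf transition threshold problem}: find the smallest $\beta$ such that
\[
\|u_0\|\ll Re^{-\beta}\quad\Longrightarrow\quad\text{stability}.
\]
For 3D Couette flow in Sobolev spaces, $\beta\le\frac32$ was proved in \cite{BGM}, and $\beta\le1$ in \cite{WZ,CWZ2}. For 3D plane Poiseuille flow with no-slip walls, Chen, Ding, Lin and Zhang \cite{CDLZ} proved $\beta\le\frac74$. For the pipe the conjecture is $\beta\le1$, and the reported exponents range from $1$ to $\frac32$ \cite{HJM,Mes}. We know of no earlier proof of any bound on $\beta$ for the pipe.

Let $\D$ be the unit disk, $\Omega=\D\times(\R/L_z\mathbb Z)$, $r=(x_1^2+x_2^2)^{1/2}$, $V=1-r^2$ and $\nu=Re^{-1}$. A perturbation $u$ of the flow $(0,0,V)$ satisfies
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_tu-\nu\Delta u+V\pa_zu+(0,0,u\cdot\na V)+u\cdot\na u+\na P=0,\\
&\na\cdot u=0,\quad u|_{r=1}=0,\quad u|_{t=0}=u_0,
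\end{aligned}\right.
\end{equation}
where $P$ is periodic in $z$. Let $\PP$ be the Leray projection onto $L^2_\sigma(\Omega)$, and let $H^1_\sigma=H_0^1\cap L^2_\sigma$. The linearized operator is
\[
\cL_\nu u=\PP\big(\nu\Delta u-V\pa_zu-(0,0,u\cdot\na V)\big),\qquad D(\cL_\nu)=H^2\cap H^1_\sigma .
\]
It has compact resolvent and generates an analytic semigroup. Let $m(\nu)$ be the largest real part of its eigenvalues. Chen, Wei and Zhang \cite[Theorem 1.1]{CWZ} proved that there is an absolute constant $c_*>0$ such that
\begin{equation}\label{CWZ}
\nu(L_z+1)\le c_*\quad\Longrightarrow\quad m(\nu)\le-c\nu<0,
\end{equation}
with $c$ independent of $\nu$. This statement gives no bound on the semigroup or the resolvent in terms of $\nu$.

Our first result gives the optimal constant in \eqref{CWZ} and bounds of optimal order for both. We write $P_0$ for the average in $z$, $P_{\ne}=1-P_0$, and $j=2.4048\ldots$ for the first positive zero of the Bessel function $J_0$. Operator norms are taken in $L^2_\sigma$.

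\begin{Theorem}\label{thm:lin}
There are absolute constants $c_0,c,C>0$ such that, if $0<\nu L_z\le c_0$, then $m(\nu)=-j^2\nu$ and, for $t\ge0$,
\[
\|e^{t\cL_\nu}\|\le C(1+\nu^{-1})e^{-j^2\nu t},\qquad
\|e^{t\cL_\nu}P_{\ne}\|\le C(1+\nu^{-1})e^{-c(\nu/L_z)^{1/2}t}.
\]
If also $\nu\le1$, then
\[
c\nu^{-1}\le\sup_{t\ge0}\|e^{t\cL_\nu}\|\le C\nu^{-1},\qquad
c\nu^{-2}\le\sup_{\re s\ge0}\|(s-\cL_\nu)^{-1}\|\le C\nu^{-2}.
\]
\end{Theorem}

Our main result extends the stability to the nonlinear equations.

\begin{Theorem}\label{thm:nl}
For every $L_z>0$ there are $\nu_0,c,C>0$ with the following property. If $0<\nu\le\nu_0$, $u_0\in H^3\cap H^1_\sigma$ and
\[
\|u_0\|_{H^3}\le c\,\nu^{4/3},
\]
then the strong solution of \eqref{NS} is global, and
\[
\|P_0u(t)\|_{H^1}\le C\nu^{-1}e^{-\nu t}\|u_0\|_{H^3},\qquad
\|P_{\ne}u(t)\|_{H^1}\le C\nu^{-1/3}e^{-c\nu^{1/2}t}\|u_0\|_{H^3}.
\]
\end{Theorem}

Thus $\beta\le\frac43$. In particular, $\frac32$ is not the asymptotic threshold for $H^3$ perturbations of a fixed period.

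Two natural statements remain unproved. We do not reach the conjectured bound $\beta\le1$. We also do not obtain linear stability for all pairs $(\nu,L_z)$; for the axisymmetric case of that problem, see \cite{Her}.

From \cite{CWZ} we use \eqref{CWZ}, an energy identity, a Hardy inequality and a lower bound for a scalar boundary layer. Each is stated where it is used, with the numbering of the arXiv version. The resolvent estimates for the coupled system are proved here by a different argument. Standard facts about the Stokes operator and strong solutions can be found in \cite{Soh}.

\smallskip
We use the following notation.
\begin{itemize}
\item $u_\perp=(u^1,u^2)$, $W=x_1u^1+x_2u^2$ and $\cB_vu=v\pa_zu+(u\cdot\na v)e_z$. Thus $\cB_Vu=V\pa_zu-2We_z$.
\item The constants in $\les$ and $\asymp$ are absolute, except in Sections \ref{sec:st} and \ref{sec:nl}, where they may depend on $L_z$.
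\item A field has mode $(n,l)$ if its cylindrical components are $e^{\ir(n\theta+lz)}$ times functions of $r$. When $l\neq0$ we assume $l>0$ and $n\ge0$, by conjugation and reflection. Integrals over $\Omega$ are divided by $2\pi L_z$.
\item $R=l/\nu$, $N=\max(n,1)$, $k=(n^2+l^2r^2)^{1/2}$, $\kappa=(N^2r^{-2}+l^2)^{1/2}$, $\tau=2nl/k^2$ and $b=4n^2/k^2$.
\item $\langle f,g\rangle=\int_0^1f\bar g\,r\rd r$, $\|\cdot\|$ is the $L^2$ norm, and $\|g\|_1^2=\|g'\|^2+\|\kappa g\|^2$.
\item $\V=\{g:\|g\|_1<\infty,\ g(1)=0\}$, and $\|\cdot\|_{-1}$ is the norm of its dual $\V^*$.
\item $A=|R(\la-1)|^{1/2}+R^{1/3}+N+l$ and $B=(NR)^{1/4}+N+l$. Note that $B\les A$.
\end{itemize}

\section{A formulation of the linearized system}

For a mode $(n,l)$ with $l>0$, consider the resolvent system
\begin{equation}\label{res}
su-\nu\Delta u+\cB_Vu+\na P=f,\qquad \na\cdot u=0,\qquad u|_{r=1}=0.
\end{equation}
We put
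\[
\la=1+\im s/l,\quad \sigma=\re s/\nu,\quad M=\la-r^2,\quad q=(s+\ir lV)/\nu=\sigma+\ir RM .
\]
In this paper $\la$ is always real.

\subsection{Helical variables}
Use the orthonormal frame $e_r$, $e_k=(ne_\theta+lre_z)/k$, $e_h=(ne_z-lre_\theta)/k$. Define
\[
\cC\psi=\frac{k\psi}re_r+\frac{\ir(k\psi)'}ke_k,\qquad
\cC^*f=\frac krf_r+\frac{\ir k}r\Big(\frac{rf_k}k\Big)',\qquad D=-\cC^*\cC .
\]
Here $\cC^*$ is the formal adjoint of $\cC$. With $\alpha=l^2r^2/k^2$ we have
\[
D=\pa_r^2+r^{-1}\pa_r-r^{-2}(k^2-2\alpha+3\alpha^2).
\]
The last bracket is comparable to $r^2\kappa^2$; when $n=0$ it equals $l^2r^2+1$. Hence, for $g\in\V$,
\[
-\langle Dg,g\rangle=\|\cC g\|^2\asymp\|g\|_1^2,\qquad \|Dg\|_{-1}\asymp\|g\|_1 .
\]
The cylindrical formula for the curl becomes
\begin{equation}\label{curl}
\curl f=\ir\,\cC f_h-(\ir\,\cC^*f+\tau f_h)e_h .
\end{equation}

A divergence-free field has the form $u=\cC\psi+\chi e_h$, with $W=k\psi$. Up to normalization, $\psi$ and $\chi$ are the variables of Burridge and Drazin \cite{BD}. Set
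\[
Z=D\psi,\qquad Y=Z+\ir\tau\chi .
\]
Applying \eqref{curl} twice gives
\begin{equation}\label{lap}
\curl u=\ir(\cC\chi+Ye_h),\qquad \Delta u=\cC Y+(D\chi+\ir\tau Y)e_h .
\end{equation}
Moreover $(\na P)_h=0$, $\cC^*\na P=0$, $(We_z)_h=n\psi$, and
\begin{equation}\label{lift}
\cC^*(qu)=-qZ+2\ir Rr\frac{(k\psi)'}k,\qquad
\cC^*\Big(\frac2\nu We_z\Big)=2\ir Rr\frac{(k\psi)'}k+\ir Rb\psi .
\end{equation}
Apply $\cC^*$ to \eqref{res}, and also take its $e_h$ component. We obtain
\begin{equation}\label{sys}
\left\{\begin{aligned}
&qZ-DY+\ir Rb\psi=F,\\
&q\chi-D\chi-\ir\tau Y-2n\psi/\nu=G,
\end{aligned}\right.
\end{equation}
where $F=-\nu^{-1}\cC^*f$ and $G=\nu^{-1}f_h$. The no-slip condition is $\psi(1)=\psi'(1)=\chi(1)=0$.

\subsection{Some basic inequalities}
The Sobolev inequality on $[r-r/(2N+2lr),r]$, and integration of $(r|g|^2)'$, give
\begin{equation}\label{sob}
|g(r)|^2\les(N+lr)^{-1}\|g\|_1^2,\qquad r|g(r)|^2\les\|g\|\|g\|_1 .
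\end{equation}
We have $\tau\le1/r$. Since $r|k'|\le k$, we also have, for $n\ge1$,
\begin{equation}\label{mult}
\|bg\|_1\les\|g\|_1,\qquad \|\tau g\|_1\les (l/n)\|g\|_1,\qquad \|g/k\|_1\les n^{-1}\|g\|_1 .
\end{equation}

Every field $f$ of mode $(n,l)$ satisfies $\|f_h\|_1\les\|\na f\|$. For $n=0$ this holds because $f_h=-f_\theta$. For $n\ge1$, use $n|f_h|/r\le n|f_z|/r+l|f_\theta|$ and $|(n/k)'|+|(lr/k)'|\le2l$. In particular, $\chi,Y,Z$ have finite $\|\cdot\|_1$ norms when $u$ is smooth. By \eqref{curl}, we also get
\begin{equation}\label{FG}
\|F\|_{-1}+\|G\|\les\nu^{-1}\|f\|,\qquad \|F\|_1+l\|G\|_1\les\nu^{-1}\|f\|_{H^2}.
\end{equation}

The next identity is the first one in \cite[Lemma 4.1]{CWZ}, written in our variables.

\begin{Lemma}\label{lem:energy}
Let $n\ge1$ and $\sigma=0$. If $\psi,Z,\chi\in\V$ solve \eqref{sys}, then
\[
2\|kY\|_1^2=\re\langle k(F+\ir\tau G),kY\rangle+\re\langle kF,kZ\rangle .
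\]
\end{Lemma}

\begin{proof}
Put $U=kY$, $W_1=kZ$, $\widehat\Delta=\pa_r^2+r^{-1}\pa_r-k^2r^{-2}$, $\widehat\Delta_1=kDk^{-1}$ and $\widehat\Delta_1^*=k^{-1}Dk$. We have $\widehat\Delta_1+\widehat\Delta_1^*=2\widehat\Delta+\tau^2$ and $2n\tau/\nu=Rb$. So \eqref{sys} gives
\[
qU-2\widehat\Delta U+\widehat\Delta_1^*W_1=k(F+\ir\tau G),\qquad
qW_1-\widehat\Delta_1U+\ir RbW=kF .
\]
Pair these equations with $U$ and $W_1$, add, and take the real part. The cross terms cancel, and $\langle bW,W_1\rangle=-4n^2\|\cC\psi\|^2$ is real.
\end{proof}

\section{Key ideas and outline of the proof}

\subsection{Two classes of forcing}
We need estimates of the right order both for rough forces and for smooth ones, as in the channel \cite{CDLZ}. We measure a force by the response of the scalar operator $\ir RM-D$. Section \ref{sec:scalar} bounds this response for both classes, so the coupled system has to be solved only once.

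\subsection{Solving the coupled system}
Following \cite{CLWZ,CWZ}, we first replace $\psi'(1)=0$ by the artificial condition $Z(1)=0$. The scalar estimates control all unknowns by $\psi$ and $Y$, and Lemma \ref{lem:energy} controls $Y$. To control $\psi$ we use a coercivity estimate for the regularized Rayleigh equation, which is uniform in the regularization. If we regularize on a scale much thinner than the viscous critical layer, the error can be absorbed. This works for all $\la$ at once. A scalar boundary layer then restores the no-slip condition.

\subsection{Straightening the streak}
A perturbation of size $\nu\eta$ creates a streak $v(t,x_1,x_2)e_z$ of size $\eta$. Our estimates allow $\cB_vu$ as a force only when $\eta\ll\nu^{2/3}$. However, up to $O(\eta^2)$, a diffeomorphism of the disk carries $V+v$ to a multiple of $V$. The associated Piola transformation preserves the divergence, the boundary condition and the form of $\cB$. A change of time removes the multiple. The streak then enters mainly through the pressure and the viscous term, and these errors are small for $\eta\ll\nu^{1/3}$. Coordinates and unknowns adapted to the streak were used for Couette flow in \cite{BGM,WZ,CWZ2}.

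\smallskip
In Sections \ref{sec:scalar}--\ref{sec:noslip} we assume
\begin{equation}\label{small}
0<\nu\le c_1\min(l,1),
\end{equation}
where $c_1\le\min(1,c_*/2)$ is a small absolute constant.

\section{The approximate elliptic equation}\label{sec:scalar}

Let $h=\ir RM-D$. By the Lax--Milgram lemma, $h:\V\to\V^*$ is invertible. Define
\begin{gather*}
r_*=\min(1,|\la|^{1/2}+R^{-1/4}),\qquad \delta=(Rr_*)^{-1/3},\qquad \epsilon=r_*\delta=(R\delta^2)^{-1},\\
\fm=R(|M|+\epsilon),\qquad \varrho=(R(r+r_*))^{1/3}.
\end{gather*}
We have $\delta\le R^{-1/4}\le r_*$, $\varrho\ge\delta^{-1}$ and $r\les r_*+|M|^{1/2}$. Also $\varrho\asymp\delta^{-1}$ for $r\le4r_*$, while $|M|\asymp r^2$ for $r\ge4r_*$. Together with $\int(|M|+\epsilon)^{-2}r\rd r\le\epsilon^{-1}$, these facts give
\begin{equation}\label{scales}
\varrho^2\les\fm,\qquad Rr\les\delta^{-3}+R|M|^{1/2}\les\fm/\delta,\qquad \|\varrho/\fm\|^2\les R^{-1}.
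\end{equation}
We use the norms
\[
\|g\|_\cH=\|g\|_1+\|\varrho g\|,\qquad [g]=\|g\|_\cH+B^2\|g\|_{-1},\qquad \|F\|_\cY=[h^{-1}F].
\]
The norm on $\V^*$ dual to $\|\cdot\|_\cH$ is $\|\cdot\|_{\cH^*}$. Since $(N+l)^2\|g\|_{-1}\les\|g\|_1$, we may replace $B^2$ by $(NR)^{1/2}$ in $[g]$, up to constants.

Let $Z_a$ solve $hZ_a=0$ with $Z_a(1)=1$ and $\|Z_a\|_1<\infty$. Let $\psi_a\in\V$ solve $D\psi_a=Z_a$.

\begin{Proposition}\label{prop:layer}
We have
\[
[Z_a]\les A^{1/2},\quad \|Z_a/r\|\les A^{-1/2},\quad \|\psi_a\|_1\les A^{-3/2},\quad |\psi_a'(1)|\gtrsim A^{-1}.
\]
\end{Proposition}

\begin{Proposition}\label{prop:free}
For $F\in\V^*$, and for any $\varphi$ with $\|\varphi\|_1<\infty$,
\[
\|F\|_\cY\les\|F\|_{\cH^*},\qquad \|\varphi\|_\cY\les(NR)^{-1/2}\|\varphi\|_1 .
\]
\end{Proposition}

Both proofs use a weighted energy estimate. Put $\vv g^2=\|g\|_1^2+\|\fm^{1/2}g\|^2$, with dual norm $\vv\cdot_*$. By \eqref{scales}, $\|g\|_\cH\les\vv g$.

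\begin{Lemma}\label{lem:weight}
There is $c'>0$ such that, if $w>0$ is Lipschitz on $[0,1]$ and $|w'|\le c'w(\fm+\kappa^2)^{1/2}$, then
\[
\vv{wg}\les\vv{w\,hg}_*\qquad(g\in\V).
\]
Moreover, $\|g\|\les\|hg/\fm\|$.
\end{Lemma}

\begin{proof}
First take $w=1$, and put $S=\vv{hg}_*\vv g$. The real part of $\langle hg,g\rangle$ gives $\|g\|_1^2\les S$. Let $\omega=M/(|M|+\epsilon)$. By \eqref{scales}, $|\omega'|\les\delta^{-1}$, so $\vv{\omega g}\les\vv g$. The imaginary part of $\langle hg,\omega g\rangle$ gives
\[
R\langle\omega Mg,g\rangle\les S+\delta^{-1}\|g'\|\|g\|\les S+S^{1/2}\vv g .
\]
Where $|M|\ge\epsilon$ we have $\fm\les R\omega M$. The set $\{|M|\le\epsilon\}$ has length $\les\epsilon(|\la|+\epsilon)^{-1/2}\les\delta$. By \eqref{sob}, its contribution to $\|\fm^{1/2}g\|^2$ is $\les\delta^{-1}\|g\|\|g\|_1$. Hence $\vv g^2\les S+S^{1/2}\vv g$, which proves the case $w=1$.

In general, put $\tilde g=wg$ and $d=w'/w$. For $\phi\in\V$,
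\[
\langle h\tilde g-w\,hg,\phi\rangle=\langle d\tilde g,\phi'\rangle-\langle d\tilde g',\phi\rangle+\langle d^2\tilde g,\phi\rangle=O\big(c'\vv{\tilde g}\,\vv\phi\big).
\]
This error is absorbed when $c'$ is small.

For the last assertion take $w=(R|M|+K\delta^{-2})^{-1/2}$, with $K$ a large constant. Then $w\asymp\fm^{-1/2}$, and $|w'|/w\les K^{-1/2}\delta^{-1}$ by \eqref{scales}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:layer}]
The lower bound is due to Chen, Wei and Zhang, and holds for all real $\la$ under \eqref{small}. For $n\ge1$ it is \cite[Proposition 5.1]{CWZ}, whose unknowns are $U=kZ_a/k(1)$ and $W=k\psi_a/k(1)$. For $n=0$ it is \cite[Proposition 7.2]{CWZ}.

For the upper bounds, let $w_0=K+A(1-r)$ with $K\ge1$. We claim that
\begin{equation}\label{A2}
A^2\les w_0(\fm+\kappa^2).
\end{equation}
Indeed, $A^2\les\fm+\kappa^2+R(1-r)+R^{2/3}$. For $r\ge\frac12$, the last two terms are $\le R^{2/3}w_0\les\fm w_0$. For $r\le\frac12$ we have $A\les w_0$, and either $A^2\les\fm+\kappa^2$ or $A\les R^{1/2}\le\fm$. This proves \eqref{A2}. It follows that $w=w_0^2$ is admissible in Lemma \ref{lem:weight} for a large constant $K$.

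Take a cutoff $\zeta$ supported in $1-r\le(2A)^{-1}$, with $\zeta(1)=1$ and $|\zeta'|\les A$. On its support, $w\les1$ and $\fm+\kappa^2\les A^2$. Thus $\vv{w\zeta}+\vv{w\,h\zeta}_*\les A^{1/2}$. Lemma \ref{lem:weight}, applied to $Z_a-\zeta$, gives
\[
\vv{w_0^2Z_a}\les A^{1/2},\qquad\text{and so}\qquad \|w_0Z_a\|\les A^{-1/2}
\]
by \eqref{A2}. Hardy's inequality at $r=1$ now gives
\[
\|\psi_a\|_1\asymp\|Z_a\|_{-1}\les\|(1-r)Z_a\|\les A^{-3/2}.
\]
The bound on $[Z_a]$ follows from $B\les A$. The bound on $\|Z_a/r\|$ follows because $w_0\gtrsim A$ for $r\le\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:free}]
{\bf Case 1.} $N\delta\ge r_*$.

Here $\kappa^4\gtrsim NR$ for $r\le4r_*$, and $\kappa^2\fm\gtrsim NR$ for $r\ge4r_*$. Hence $\vv\varphi_*\les(NR)^{-1/2}\|\varphi\|_1$. By duality, $[g]\les\vv g$ on $\V$. Both claims follow from Lemma \ref{lem:weight}.

\smallskip\noindent{\bf Case 2.} $N\delta\le r_*$.

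Here $\delta^2\le(NR)^{-1/2}$. Let $p=\ir RM+\delta^{-2}$, so that $|p|\asymp\fm$ and $|p'|\les|p|/\delta$. By \eqref{sob} and \eqref{scales},
\begin{equation}\label{phip}
\|\varphi/p\|_\cH\les\delta^2\|\varphi\|_1+\|\varrho/\fm\|\,\|\varphi\|_{L^\infty}\les(NR)^{-1/2}\|\varphi\|_1 .
\end{equation}
We have the identity
\begin{equation}\label{dec}
h^{-1}\varphi=\frac\varphi p-\frac{\varphi(1)}{p(1)}Z_a+h^{-1}F_0,\qquad F_0=(\delta^{-2}+D)\frac\varphi p,
\end{equation}
and $\|F_0\|_{\cH^*}\les\|\varphi/p\|_\cH$. Put $a=|p(1)|^{1/2}$. Then $a\gtrsim R^{1/3}$, $a\ge\delta^{-1}$ and $A\les a+N+l$. By \eqref{sob} and Proposition \ref{prop:layer},
\[
\Big|\frac{\varphi(1)}{p(1)}\Big|\,[Z_a]\les\big(N^{-1/2}a^{-3/2}+a^{-2}\big)\|\varphi\|_1\les(NR)^{-1/2}\|\varphi\|_1 .
\]

Lemma \ref{lem:weight} gives $\|h^{-1}F\|_\cH\les\|F\|_{\cH^*}$. So \eqref{dec} yields $\|h^{-1}\varphi\|_\cH\les(NR)^{-1/2}\|\varphi\|_1$. The same holds for the adjoint of $h$, by conjugation. By duality,
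\[
\|h^{-1}F\|_{-1}\les(NR)^{-1/2}\|F\|_{\cH^*},
\]
and the first claim follows. Finally, Lemma \ref{lem:hilbert} gives $\|\varphi/p\|_{-1}\les(NR)^{-1}\|\varphi\|_1$. All three terms of \eqref{dec} are now bounded in $[\,\cdot\,]$, which proves the second claim.
\end{proof}

\section{The linearized system with artificial boundary condition}

\begin{Proposition}\label{prop:art}
Let $\sigma=0$. If $\psi,Z,\chi\in\V$ solve \eqref{sys}, then
\[
[Z]\les\|F\|_\cY+\frac lN\|G\|_\cY,\qquad l\|\chi\|_\cH\les\|F\|_\cY+l\|G\|_\cY .
\]
\end{Proposition}

\begin{proof}
For $n=0$ the system is $hZ=F$, $h\chi=G$, and there is nothing to prove. Let $n\ge1$ and $\cD_1=\|F\|_\cY+(l/n)\|G\|_\cY$. Define
\[
\chi^0=h^{-1}G,\quad Z^0=h^{-1}\big(F+\ir D(\tau\chi^0)\big),\quad \psi^0=D^{-1}Z^0,\quad Y^0=Z^0+\ir\tau\chi^0 .
\]
By \eqref{mult} and Proposition \ref{prop:free},
\[
[Z^0]+\|Y^0\|_1+(nR)^{1/2}\|\psi^0\|_1\les\cD_1 .
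\]
Write $\psi^1=\psi-\psi^0$, and define $Z^1,\chi^1,Y^1$ in the same way. They solve \eqref{sys} with the forces
\[
F^1=-\ir Rb\psi^0,\qquad G^1=\ir\tau Y^0+2n\psi^0/\nu .
\]
Put $E=(nR)^{1/2}\|\psi^1\|_1$.

\smallskip\noindent{\bf Step 1.} The scalar estimates. We have
\[
h\chi^1=\ir\tau Y+2n\psi/\nu,\qquad hZ^1=\ir D(\tau\chi^1)-\ir Rb\psi .
\]
Since $l\|\tau Y\|_{\cH^*}\le\|\tau Y\|\le\|Y\|_1$, Proposition \ref{prop:free} gives
\begin{equation}\label{s1}
l\|\chi^1\|_\cH+[Z^1]\les\cD_1+E+\|Y^1\|_1 .
\end{equation}

\noindent{\bf Step 2.} The energy identity. Note that $F^1+\ir\tau G^1=-\tau^2Y^0$ and $k\tau^2\le4l^2/n$. Lemma \ref{lem:energy} gives
\[
\|kY^1\|_1^2\les n^{-1}\|Y^0\|_1\|kY^1\|_1+n^2R\|\psi^0\|_1\|\psi^1\|_1 .
\]
By \eqref{mult}, it follows that
\begin{equation}\label{s2}
n^{1/2}\|Y^1\|_1\les\cD_1+(\cD_1E)^{1/2}.
\end{equation}

\noindent{\bf Step 3.} The Rayleigh equation. For $K\ge1$ let $p_K=\ir R(M-\ir\epsilon/K)$. The first equation of the system reads
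\[
p_KZ^1+\ir Rb\psi^1=K^{-1}\delta^{-2}Z^1+DY^1-\ir Rb\psi^0 .
\]
Pair it with $\phi=\psi^1/\overline{p_K}$. The left side becomes
\[
-\|\cC\psi^1\|^2+\int_0^1\frac{b|\psi^1|^2}{M-\ir\epsilon/K}\,r\rd r .
\]
By Lemma \ref{lem:ray}, its modulus is $\gtrsim\|\psi^1\|_1^2$, uniformly in $K$. By \eqref{sob} and \eqref{scales},
\[
\|\phi\|\le CK^{1/2}\delta(nR)^{-1/2}\|\psi^1\|_1,\qquad
\|\phi\|_1\le C_K\big(\delta^2\|\psi^1\|_1+\delta^{-1}\|\phi\|\big)\le C_KR^{-1/2}\|\psi^1\|_1 .
\]
Lemma \ref{lem:hilbert} gives $R|\langle b\psi^0,\phi\rangle|\les\|\psi^0\|_1\|\psi^1\|_1$. Since $\delta^{-1}\|Z^1\|\le[Z^1]$, we conclude that
\begin{equation}\label{s3}
E\le CK^{-1/2}[Z^1]+C_Kn^{1/2}\|Y^1\|_1+C\cD_1,
\end{equation}
where $C$ does not depend on $K$.

\smallskip
Insert \eqref{s1} and \eqref{s2} into \eqref{s3}, and fix $K$ large. Then $E\les\cD_1+(\cD_1E)^{1/2}$, so $E\les\cD_1$. Now \eqref{s1} and \eqref{s2} give $l\|\chi^1\|_\cH+[Z^1]\les\cD_1$. Adding back $\chi^0$ and $Z^0$ proves the proposition.
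\end{proof}

\section{The linearized system with no-slip boundary condition}\label{sec:noslip}

\begin{Proposition}\label{prop:res}
There is $c_2\in(0,\frac12]$ such that, if $|\re s|\le c_2(\nu l)^{1/2}$, every smooth solution of \eqref{res} satisfies
\begin{equation}\label{main}
B^2\|\psi\|_1+l\|\chi\|_\cH\les\cD:=\|F\|_\cY+l\|G\|_\cY .
\end{equation}
In particular, for any decomposition $f=f_1+f_2$,
\begin{equation}\label{main2}
R^{1/2}\|W\|+R^{1/4}l\|u\|\les\cD\les\nu^{-1}\big(\|f_1\|+R^{-1/2}\|f_2\|_{H^2}\big).
\end{equation}
\end{Proposition}

\begin{proof}
First let $\sigma=0$. Put $d=Z(1)$, $Z_e=Z-dZ_a$ and $\psi_e=\psi-d\psi_a$. Then $\psi_e,Z_e,\chi\in\V$ solve \eqref{sys} with the forces
\[
F_e=F-\ir dRb\psi_a,\qquad G_e=G+d(\ir\tau Z_a+2n\psi_a/\nu).
\]
By Proposition \ref{prop:layer} and \eqref{mult},
\[
l\|\tau Z_a\|_{\cH^*}\les\min\big(\|Z_a/r\|,\,l^2\|Z_a\|_{-1}\big)\les\min(A^{-1/2},l^2A^{-3/2})\le lA^{-1}.
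\]
Put $\Theta=R^{1/2}A^{-3/2}+lA^{-1}$. Propositions \ref{prop:free} and \ref{prop:art} give
\begin{equation}\label{Ze}
[Z_e]\les\cD+|d|\Theta,\qquad l\|\chi\|_\cH\les\cD+|d|\big(\Theta+B^2A^{-3/2}\big).
\end{equation}

Pair $D\psi_e=Z_e$ with $r\psi_e'$ and integrate by parts. This gives
\[
|\psi_e'(1)|^2\les\|Z_e\|\|\psi_e\|_1+\|\psi_e\|_1^2 .
\]
We have $\|\psi_e\|_1\les B^{-2}[Z_e]$ and $\|Z_e\|^2\le\|Z_e\|_1\|Z_e\|_{-1}\le B^{-2}[Z_e]^2$. Thus $|\psi_e'(1)|\les B^{-3/2}[Z_e]$. The no-slip condition says $d\psi_a'(1)=-\psi_e'(1)$, so
\[
|d|\les AB^{-3/2}(\cD+|d|\Theta).
\]
Since $A\ge R^{1/3}$ and $B\ge R^{1/4}+l$,
\[
AB^{-3/2}\Theta\le R^{1/2}A^{-1/2}B^{-3/2}+B^{-1/2}\le2R^{-1/24}.
\]
For $c_1$ small we therefore get $|d|\les AB^{-3/2}\cD$. As $B\les A$, this implies $|d|(\Theta+B^2A^{-3/2})\les\cD$. Now \eqref{main} follows from \eqref{Ze} and $\|\psi_a\|_1\les A^{-3/2}$.

For $|\sigma|\le c_2R^{1/2}$, move $\sigma Z$ and $\sigma\chi$ to the right side. They are absorbed for small $c_2$, because
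\[
\|\sigma Z\|_\cY\les c_2B^2\|\psi\|_1,\qquad \|\sigma\chi\|_\cY\les|\sigma|\delta^2\|\chi\|_\cH\le c_2\|\chi\|_\cH .
\]

The first inequality in \eqref{main2} follows from $B^2\ge\max(R^{1/2},R^{1/4}l)$ and $\varrho\ge R^{1/4}$. The second follows from \eqref{FG} and Proposition \ref{prop:free}.
\end{proof}

When $n=0$ we have $h\chi=G-\sigma\chi$ and $|\sigma|\le c_2\fm$. After decreasing $c_2$, Lemma \ref{lem:weight} gives
\begin{equation}\label{swirl}
\|\chi\|\les\|G/\fm\|\qquad(n=0).
\end{equation}

\section{Linear stability for general perturbations}

We now prove Theorem \ref{thm:lin}. The axial Fourier modes are orthogonal and invariant, so we treat them separately.

\subsection{The zero mode}
Let $\mathsf A$ be the Stokes operator of the disk, and let $e^{T\Delta}$ be the Dirichlet heat semigroup. For $z$-independent data,
\[
u_\perp(t)=e^{-\nu t\mathsf A}u_{0,\perp},\qquad u_z(t)=e^{\nu t\Delta}u_{0,z}+\nu^{-1}\mathsf K(\nu t)u_{0,\perp},
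\]
where $\mathsf K(T)=2\int_0^Te^{(T-T')\Delta}\,x_\perp\cdot e^{-T'\mathsf A}\rd T'$.

The first Dirichlet eigenvalue is $j^2$. The first eigenvalue of $\mathsf A$ is strictly larger, because no nonzero constant planar vector times $J_0(jr)$ is divergence free. Hence $\|\mathsf K(T)\|\les e^{-j^2T}$. Also, $J_0(jr)e_z$ is an eigenfunction of $\cL_\nu$ with eigenvalue $-j^2\nu$.

The operator $\mathsf K$ does not depend on $\nu$ or $L_z$, and
\[
\int_0^\infty\mathsf K\rd T=2(-\Delta)^{-1}x_\perp\cdot\mathsf A^{-1}\ne0 .
\]
This proves both lower bounds of the theorem, the second one at $s=0$.

\subsection{The nonzero modes}
Suppose first that $\nu\le c_1$, and take $c_0\le c_1$. Then \eqref{CWZ} applies, and \eqref{small} holds for all $l\ge2\pi/L_z$. Put $\gamma=(\nu l)^{1/2}$. By \eqref{CWZ} and Proposition \ref{prop:res}, every eigenvalue with axial wave number $l$ satisfies $\re s<-c_2\gamma$. The semigroup is analytic, so we may use the Laplace transform and Plancherel's theorem on the line $\re s=-c_2\gamma$. By density, Proposition \ref{prop:res} holds there for $f\in L^2$.

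Let $u=e^{t\cL_\nu}u_0$ have mode $(n,l)$. Let $u^{(1)}$ be the divergence-free, no-slip solution of
\[
\pa_tu^{(1)}+\gamma u^{(1)}-\nu\Delta u^{(1)}+V\pa_zu^{(1)}+\na P^{(1)}=0,\qquad u^{(1)}(0)=u_0 .
\]
Then $\|u^{(1)}(t)\|\le e^{-\gamma t}\|u_0\|$. The difference $u-u^{(1)}$ solves the linearized equation with zero data and force $\gamma u^{(1)}+2W^{(1)}e_z$. By \eqref{lift}, \eqref{FG} and Proposition \ref{prop:free}, the quantity $\cD$ for this force is at most $CR$ times the norm of the Laplace transform of $u^{(1)}$. Thus \eqref{main2} gives
\[
\gamma^{-1/2}\|e^{c_2\gamma t}W\|_{L^2_tL^2}+\gamma^{1/2}\|e^{c_2\gamma t}u\|_{L^2_tL^2}
\les\Big(\frac{R^{1/2}}\gamma+\frac{R^{3/4}}l+1\Big)\|u_0\|\les\nu^{-1}\|u_0\| .
\]
The energy identity gives $\|u(t)\|\le\|u(t')\|+2\int_{t'}^t\|W\|$ for $t'\le t$. Take $t'=0$ if $t\le\gamma^{-1}$, and otherwise average over $t'\in[t-\gamma^{-1},t]$. We obtain
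\[
\|u(t)\|\les\nu^{-1}e^{-c_2\gamma t}\|u_0\| .
\]
For $c_0$ small, $c_2\gamma=c_2\nu R^{1/2}>j^2\nu$.

Suppose next that $\nu\ge c_1$. For $c_0$ small we have $l\ge2\pi c_1/c_0\ge1$ and $\nu l^2\ge2$. The energy identity then gives decay at the rate
\[
\nu j^2+\nu l^2-1\ge\nu j^2+(\nu l/2)^{1/2}.
\]

This proves the semigroup bounds and $m(\nu)=-j^2\nu$. The upper bound for the resolvent follows by integrating in $t$. \qed

\section{Space-time estimates}\label{sec:st}

From now on $L_z$ is fixed and $\nu\le\nu_0(L_z)$. Put $\gamma_0=c_2(2\pi\nu/L_z)^{1/2}$, and write
\[
\|g\|_{L^pX}=\|e^{\gamma_0t}g\|_{L^p(0,T;X)}.
\]
For fields with a single axial wave number $l\ne0$, define
\begin{align*}
\|f\|_\cF&=\inf_{f=f_1+f_2}\big(\nu^{-1/2}\|f_1\|_{L^2L^2}+|l|^{-1/2}\|f_2\|_{L^2H^2}\big),\\
\|u\|_\cX&=\nu^{1/6}\big(\|u_\perp\|_{L^2L^2}+\|r\pa_zu\|_{L^2L^2}\big)+\nu^{1/4}\|\pa_zu\|_{L^2L^2}\\
&\quad+\nu^{1/2}\|u\|_{L^2H^1}+\nu^{1/3}\|u\|_{L^\infty H^1}+\nu^{5/6}\|u\|_{L^2H^2}.
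\end{align*}

\begin{Proposition}\label{prop:st}
Let $u$ be a strong solution, with axial wave number $l\ne0$, of
\[
\pa_tu-\nu\Delta u+\cB_Vu+\na P=f,\qquad\na\cdot u=0,\qquad u|_{r=1}=0 .
\]
Then, uniformly in $l$ and $T$,
\[
\|u\|_\cX+\nu^{1/3}\|\na P\|_\cF\les\|u(0)\|_{H^2}+\|f\|_\cF .
\]
\end{Proposition}

\begin{proof}
Take $l>0$. Subtracting $e^{-lt}u(0)$ from $u$ changes the force by $e^{-lt}(l-\cB_V+\nu\Delta)u(0)$. This has $\cF$ norm $\les\|u(0)\|_{H^2}$: put the viscous term in $f_1$ and the rest in $f_2$. So we may assume $u(0)=0$. Fix a decomposition $f=f_1+f_2$, and extend both parts by zero for $t>T$.

\smallskip\noindent{\bf Step 1.} Estimates on the line $\re s=-\gamma_0$.

Consider \eqref{res} for a mode $(n,l)$, and put $\Gamma=\nu^{-1/2}\|f_1\|+l^{-1/2}\|f_2\|_{H^2}$. By Proposition \ref{prop:res},
\[
B^2\|\psi\|_1+l\|\chi\|_\cH\les\nu^{-1/2}\Gamma .
\]
Young's inequality gives $(N+l)B^{-2}\les\min(\nu^{1/3},l^{-1})$. We also have $\|W\|\les\|\psi\|_1$ and $\|W\|_{H^1}\les(N+l)\|\psi\|_1$. Therefore
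\begin{equation}\label{Wb}
l^{1/2}(\|W\|+\|\psi\|_1)+\nu^{1/6}\big(\|W\|_{H^1}+l\|\psi\|_1\big)+\nu^{1/3}l^{1/2}\|W\|_{H^1}\les\Gamma .
\end{equation}
We claim that also
\begin{equation}\label{ub}
\nu^{1/6}\big(\|u_\perp\|+l\|ru\|\big)+\nu^{1/4}l\|u\|+\nu^{1/2}\|\na u\|\les\Gamma .
\end{equation}
The bounds on $l\|ru\|$ and $l\|u\|$ follow from \eqref{Wb} and $\varrho\ge\max(R^{1/3}r,R^{1/4})$.

For $n\ge1$, we have $\|u_\perp\|\les\|\psi\|_1+l\|r\chi\|$, which suffices. For $n=0$, the field $f_{2,\perp}\in H^2(\D)\subset C^{1/3}$ vanishes at the origin. Thus $|f_{2,h}|\les R^{-1/3}\varrho\|f_2\|_{H^2}$, and \eqref{swirl} and \eqref{scales} give
\[
\|\chi\|\les\nu^{-1}\big(R^{-1/2}\|f_1\|+R^{-5/6}\|f_2\|_{H^2}\big)\les\nu^{-1/6}\Gamma .
\]

For the gradient, pair the first equation of \eqref{sys} with $\psi$ and take the real part. We have $\langle DY,\psi\rangle=\langle Y,Z\rangle$ by the no-slip condition, and $|\re\langle qZ,\psi\rangle|\les R\|\psi\|_1^2$. Hence
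\[
\|Z\|^2\les\|\chi\|_1^2+R\|\psi\|_1^2+\nu^{-1}\|f\|\|\psi\|_1\les\nu^{-1}\Gamma^2 .
\]
By \eqref{lap}, $\|\na u\|=\|\curl u\|\les\|\chi\|_1+\|Z\|$. This proves \eqref{ub}.

We now sum over $n$ and use Plancherel's theorem. The bounds on $W$ and $u$ in \eqref{Wb} and \eqref{ub} then hold in weighted $L^2$ in time, with
\[
\Gamma=\nu^{-1/2}\|f_1\|_{L^2L^2}+l^{-1/2}\|f_2\|_{L^2H^2}.
\]

\noindent{\bf Step 2.} The $H^1$ energy estimate.

Let $\na P_1=-(1-\PP)\cB_Vu$. Then $\Delta P_1=4\pa_zW$ and $\pa_rP_1|_{r=1}=0$, so
\[
\|\na P_1\|\les\|W\|,\qquad\|\na P_1\|_{H^1}\les l\|W\|,\qquad\|\na P_1\|_{H^2}\les l\|W\|_{H^1}.
\]
With $g=2We_z-\na P_1+\PP f_2$, the equation is
\[
\pa_tu-\nu\PP\Delta u=(g-V\pa_zu)+\PP f_1,\qquad g-V\pa_zu\in L^2_\sigma .
\]
We use \eqref{Wb}, the condition $W|_{r=1}=0$, and the trace inequality $\|v\|_{L^2(\pa\Omega)}^2\les\|v\|\|v\|_{H^1}$. They give
\[
\|g\|_{L^2H^1}\les\nu^{-1/6}\Gamma,\qquad\|g\|_{L^2L^2(\pa\Omega)}\les\Gamma .
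\]
Pair the equation with $-\PP\Delta u$. Integration by parts gives
\[
|\re\langle g-V\pa_zu,\Delta u\rangle|\les\big(\|\na g\|+l\|ru\|\big)\|\na u\|+\|g\|_{L^2(\pa\Omega)}\|\na u\|^{1/2}\|u\|_{H^2}^{1/2}.
\]
Put $X=\|u\|_{L^2H^2}\asymp\|\PP\Delta u\|_{L^2L^2}$. The time weight contributes $\gamma_0\|\na u\|_{L^2L^2}^2\les\nu^{-1/2}\Gamma^2$. Thus \eqref{ub} gives
\[
\|u\|_{L^\infty H^1}^2+\nu X^2\les\nu^{-2/3}\Gamma^2+\nu^{-1/4}\Gamma^{3/2}X^{1/2}+\nu^{1/2}\Gamma X .
\]
By Young's inequality the left side is $\les\nu^{-2/3}\Gamma^2$. Hence $\|u\|_\cX\les\Gamma$.

\smallskip\noindent{\bf Step 3.} The pressure. We have $\na P=\na P_1+(1-\PP)(\nu\Delta u+f)$, and $\PP$ is bounded on $L^2$ and on $H^2$. Therefore
\[
\|\na P\|_\cF\les l^{1/2}\|W\|_{L^2H^1}+\nu^{1/2}X+\Gamma\les\nu^{-1/3}\Gamma .\qedhere
\]
\end{proof}

\section{Nonlinear stability}\label{sec:nl}

We now prove Theorem \ref{thm:nl}. Put
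\[
\varepsilon_0=\|u_0\|_{H^3}\le c\nu^{4/3},\qquad\eta=\varepsilon_0/\nu\le c\nu^{1/3},
\]
and assume $u_0\ne0$. There is a maximal strong solution in $C([0,T^*);H^1_\sigma)\cap L^2_{\rm loc}H^2$, and $T^*=\infty$ if its $H^1$ norm stays bounded. The derivative $\pa_zu$ solves a linear equation with data in $H^1_\sigma$, and lies in the same class.

Write $\bar u=P_0u$ and $u_{\ne}=P_{\ne}u=\sum_{l\ne0}u_l$. In this section $x=(x_1,x_2)$.

\subsection{Decomposition of the zero mode}
Let $y_0=e^{-\nu t\mathsf A}\bar u_\perp(0)$. Define $v_1$ and $v_2$, with zero initial and boundary values, by
\begin{align*}
\pa_tv_1-\nu\Delta v_1&=2x\cdot y_0,\\
\pa_tv_2-\nu\Delta v_2&=2x\cdot(\bar u_\perp-y_0)-\bar u_\perp\cdot\na(v_1+v_2).
\end{align*}
Put $u^\flat=\bar u-(v_1+v_2)e_z$. Then $u^\flat_\perp=\bar u_\perp$, and \eqref{NS} becomes
\begin{align}
&\pa_tu^\flat-\nu\Delta u^\flat+\na\bar P=-u^\flat\cdot\na u^\flat-P_0(u_{\ne}\cdot\na u_{\ne}),\label{flat}\\
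&\pa_tu_l-\nu\Delta u_l+\cB_{V+v_1+v_2}u_l+\na P_l=-u^\flat\cdot\na u_l-u_l\cdot\na u^\flat-(u_{\ne}\cdot\na u_{\ne})_l .\label{ul}
\end{align}

The main part $v_1$ of the streak satisfies
\begin{equation}\label{v1}
\nu\|v_1(t)\|_{H^4}+\|\pa_tv_1(t)\|_{H^2}\les\varepsilon_0e^{-\nu t}.
\end{equation}
To see this, use the time $T=\nu t$. The function $\pa_tv_1$ solves the heat equation with data $2x\cdot y_0(0)\in H^2\cap H^1_0$ and force $2x\cdot\pa_Ty_0$. Since $y_0(0)\in D(\mathsf A)$, we have $\|e^T\pa_Ty_0\|_{L^2_TH^1_0}\les\varepsilon_0$. This gives the bound on $\pa_tv_1$. The bound on $v_1$ follows from $\nu\Delta v_1=\pa_tv_1-2x\cdot y_0$ by elliptic regularity.

\subsection{The change of variables}
The function $g=v_1-v_1(t,0)V$ vanishes at $x=0$ and on $\pa\D$. Fix $\vartheta\in C_c^\infty(\D)$ equal to $1$ near $0$, and set
\[
\xi(t,x)=\frac{\vartheta}2\int_0^1(\na g)(t,ax)\rd a+\frac{1-\vartheta}{2r^2}\,g\,x,\qquad\Phi(t,x)=x+\xi(t,x).
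\]
Then $2x\cdot\xi=g$, $\xi|_{\pa\D}=0$ and $\xi|_{t=0}=0$. We estimate the integral by Minkowski's inequality, in $L^2$ for its derivatives and in $L^4$ for the integral itself. With \eqref{v1} this gives
\begin{equation}\label{xi}
\|\xi\|_{H^3(\D)}\les\eta,\qquad\|\pa_t\xi\|_{H^1(\D)}\les\varepsilon_0 .
\end{equation}
In particular, $\Phi(t,\cdot)$ is a $C^1$ diffeomorphism of $\overline\D$. Moreover,
\[
(V+v_1)\circ\Phi=(1+v_1(t,0))V+\big(v_1\circ\Phi-v_1-|\xi|^2\big),
\]
and the last bracket is $O(\eta^2)$ in $W^{1,\infty}$.

Define $\mu(t)$ and $w(t,x)$ by
\[
(V+v_1+v_2)\circ\Phi=(1+\mu)V+w,\qquad w(t,0)=0 .
\]
Then
\begin{equation}\label{w}
|\mu|\les\eta+\|v_2\|_{W^{1,\infty}},\qquad\|w\|_{W^{1,\infty}}\les\eta^2+\|v_2\|_{W^{1,\infty}} .
\end{equation}
As long as $|\mu|\le\frac12$, we use the new time $\tilde t=\int_0^t(1+\mu)\asymp t$.

Let $J=\det D\Phi$. Define block diagonal matrices and a new velocity by
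\[
\mathsf M=J\operatorname{diag}\big((D\Phi)^{-1},1\big),\qquad
\mathsf G=\mathsf M\operatorname{diag}\big((D\Phi)^{-T},1\big),\qquad
\hat u_l=\mathsf M\,(u_l\circ\Phi).
\]
The Piola identity gives $\dv\hat u_l=J(\dv u_l)\circ\Phi=0$, and clearly $\hat u_l|_{r=1}=0$. For any $v(t,x)$, the chain rule gives
\begin{equation}\label{piola}
\mathsf M\,(\cB_vu_l)\circ\Phi=\cB_{v\circ\Phi}\hat u_l,\qquad\mathsf M\,(\na P_l)\circ\Phi=\mathsf G\,\na(P_l\circ\Phi).
\end{equation}

Since $H^2(\D)$ is an algebra, $\mathsf M^{\pm1}-I$ and $\mathsf G-I$ are $O(\eta)$ in $H^2(\D)$. The $L^2$, $H^1$ and $H^2$ norms of $u_l$ and $\hat u_l$ are therefore equivalent, and so are the $L^2$ norms of their planar parts. In the new coordinates the Laplacian is $\Delta+a^{ij}\pa_i\pa_j+a^i\pa_i$, with $\|a^{ij}\|_{L^\infty}+\|a^i\|_{L^4}\les\eta$. So \eqref{xi} and the Sobolev inequalities on $\D$ give
\begin{equation}\label{err}
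\begin{aligned}
\|\mathsf M(\Delta u_l)\circ\Phi-\Delta\hat u_l\|&\les\eta\|\hat u_l\|_{H^2},\\
\|\mathsf M(\pa_tu_l)\circ\Phi-\pa_t\hat u_l\|&\les\varepsilon_0\|\hat u_l\|_{H^2}.
\end{aligned}
\end{equation}

\subsection{Energy functionals}
For $T<T^*$ set
\begin{gather*}
E_0=\|e^{\nu t}u^\flat\|_{L^\infty(0,T;H^1)}+\nu^{1/2}\|e^{\nu t}u^\flat\|_{L^2(0,T;H^2)},\\
E_1=\|e^{\nu t}v_2\|_{L^\infty(0,T;W^{1,\infty})},\qquad E_2=\sum_{l\ne0}\|\hat u_l\|_\cX .
\end{gather*}
The norms $\cX$, $\cF$ and $L^pX$ are now taken in the variable $\tilde t\in(0,\tilde t(T))$. Their weight $e^{\gamma_0\tilde t}$ is at least $e^{\nu t}$. By the regularity of $\pa_zu$, the series $E_2$ converges and is continuous in $T$.

\begin{Proposition}\label{prop:boot}
Assume $E_1\le\eta$. Then
\begin{align}
E_0&\les\varepsilon_0+\nu^{-4/3}(E_0^2+E_2^2),\label{E0}\\
E_1&\les\nu^{-2}(\varepsilon_0^2+E_0^2+E_2^2).\label{E1}
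\end{align}
If also $\theta_0:=\nu^{-4/3}(\varepsilon_0+E_0)+\nu^{-2/3}(\eta^2+E_1)$ is below a small constant, then
\begin{equation}\label{E2}
E_2\les\varepsilon_0+\nu^{-4/3}E_2^2 .
\end{equation}
\end{Proposition}

We first bound the interaction of the nonzero modes.

\begin{Lemma}\label{lem:prod}
Let $S=P_0(u_{\ne,\perp}\otimes u_{\ne,\perp})$. With the sum taken over all $l$, including $l=0$,
\[
\sum_l\|(u_{\ne}\cdot\na u_{\ne})_l\|_{L^2L^2}\les\nu^{-5/6}E_2^2,\qquad\|S\|_{L^1L^2}\les\nu^{-2/3}E_2^2 .
\]
\end{Lemma}

\begin{proof}
Put $X_l=\|\hat u_l\|_\cX$. The Agmon and Gagliardo--Nirenberg inequalities on $\D$ give
\begin{align*}
\|u_{l,\perp}\|_{L^2L^\infty}&\les\|u_{l,\perp}\|_{L^2L^2}^{1/2}\|u_l\|_{L^2H^2}^{1/2}\les\nu^{-1/2}X_l,\\
\|\pa_zu_l\|_{L^2L^3}&\les\|\pa_zu_l\|_{L^2L^2}^{2/3}\|u_l\|_{L^2H^2}^{1/3}\les\nu^{-4/9}X_l,\\
\|u_{l,\perp}\|_{L^2L^4}&\les\|u_{l,\perp}\|_{L^2L^2}^{1/2}\|u_l\|_{L^2H^1}^{1/2}\les\nu^{-1/3}X_l .
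\end{align*}
The third line gives the bound on $S$. The first two give
\[
\|u_l\cdot\na u_{l'}\|_{L^2L^2}\le\|u_{l,\perp}\|_{L^2L^\infty}\|\na u_{l'}\|_{L^\infty L^2}+\|u_l\|_{L^\infty L^6}\|\pa_zu_{l'}\|_{L^2L^3}\les\nu^{-5/6}X_lX_{l'} .
\]
Sum over $l$ and $l'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boot}]
{\bf Step 1.} Estimate of $E_0$.

Apply the $H^1$ energy estimate for the Stokes system to \eqref{flat}. It costs $\nu^{-1/2}$ times the $L^2_tL^2$ norm of the force. The weight $e^{\nu t}$ is allowed because $j^2>1$. Since $\|u^\flat\cdot\na u^\flat\|\les\|u^\flat\|_{H^1}\|u^\flat\|_{H^2}$, Lemma \ref{lem:prod} gives
\[
E_0\les\varepsilon_0+\nu^{-1}E_0^2+\nu^{-4/3}E_2^2 .
\]

\noindent{\bf Step 2.} Estimate of $E_1$.

Write $\bar u_\perp=y_0+y_1+y_2$. Here $y_1$ and $y_2$ solve the planar Stokes system with zero data and the forces $-\bar u_\perp\cdot\na\bar u_\perp$ and $-\dv S=-P_0(u_{\ne}\cdot\na u_{\ne,\perp})$. As in Step 1, $\|y_1(t)\|_{H^1}\les\nu^{-1}E_0^2e^{-\nu t}$. For $a>0$ we have
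\begin{align*}
\|e^{a\Delta}\phi\|_{W^{1,\infty}}&\les a^{-3/4}e^{-2a}\|\phi\|_{L^4},\\
\|e^{-a\mathsf A}\PP\dv S\|_{L^4}&\les e^{-2a}\min\big(a^{-1/4}\|\dv S\|,\ a^{-3/4}\|S\|\big).
\end{align*}
The first is the usual heat kernel bound. The second follows from the spectral theorem, $\|y\|_{L^4}^2\les\|y\|\|\mathsf A^{1/2}y\|$, and $\|\mathsf A^{-1/2}\PP\dv S\|\le\|S\|$.

In Duhamel's formula for $v_2$, the forces $2x\cdot y_1$ and $\bar u_\perp\cdot\na(v_1+v_2)$ are bounded in $L^\infty_tL^4$. They contribute $\les\nu^{-2}E_0^2+\nu^{-1}E_0\eta$ to $E_1$. Composing the two smoothing estimates, the contribution of $2x\cdot y_2$ to $\|v_2(t)\|_{W^{1,\infty}}$ is
\[
\les\nu^{-1}\int_0^te^{-2\nu(t-t')}\min\Big(\|\dv S(t')\|,\ \big(\nu(t-t')\big)^{-1/2}\|S(t')\|\Big)\rd t' .
\]
Split this integral at $t-t'=\nu^{-1/3}$. By Lemma \ref{lem:prod}, the result is
\[
\les\nu^{-1}e^{-\nu t}\big(\nu^{-1/6}\|\dv S\|_{L^2L^2}+\nu^{-1/3}\|S\|_{L^1L^2}\big)\les\nu^{-2}e^{-\nu t}E_2^2 .
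\]
This proves \eqref{E1}.

\smallskip\noindent{\bf Step 3.} Estimate of $E_2$.

Transform \eqref{ul} by \eqref{piola} and divide by $1+\mu$. With $\Pi_l=(P_l\circ\Phi)/(1+\mu)$ we obtain
\[
\pa_{\tilde t}\hat u_l-\nu\Delta\hat u_l+\cB_V\hat u_l+\na\Pi_l=(I-\mathsf G)\na\Pi_l+f_l,\qquad\hat u_l(0)=u_l(0).
\]
By \eqref{w}, \eqref{err} and $|w|\le r\|w\|_{W^{1,\infty}}$, the remaining force satisfies
\begin{align*}
\|f_l\|\les{}&(\varepsilon_0+E_0)\|\hat u_l\|_{H^2}+(\eta^2+E_1)\big(\|r\pa_z\hat u_l\|+\|\hat u_{l,\perp}\|\big)\\
&+\|(u_{\ne}\cdot\na u_{\ne})_l\| .
\end{align*}
Here we used $\nu\eta=\varepsilon_0$, and bounded the terms containing $u^\flat$ by $\|u^\flat\|_{H^1}\|u_l\|_{H^2}$.

Multiplication by $I-\mathsf G$ has norm $O(\eta)$ on both $L^2$ and $H^2$, and hence on $\cF$. Note that $\eta\le\theta_0\nu^{1/3}$. Put $Q_l=\|\hat u_l\|_\cX+\nu^{1/3}\|\na\Pi_l\|_\cF$, which is finite. Proposition \ref{prop:st} gives
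\[
Q_l\les\|u_l(0)\|_{H^2}+\theta_0Q_l+\nu^{-1/2}\|(u_{\ne}\cdot\na u_{\ne})_l\|_{L^2L^2}.
\]
Absorb $\theta_0Q_l$ and sum over $l$. By Cauchy--Schwarz, $\sum_{l\neq0}\|u_l(0)\|_{H^2}\les\|\pa_zu_0\|_{H^2}$. Lemma \ref{lem:prod} now gives \eqref{E2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nl}}
For a large constant $K$, the inequalities
\[
E_0+E_2\le K\varepsilon_0,\qquad E_1\le\eta
\]
hold for small $T$. As long as they hold, \eqref{E1} gives $E_1\le CK^2\eta^2$. Hence $\theta_0\le C(Kc+K^2c^2)$. For small $c$, \eqref{E0} and \eqref{E2} then give
\[
E_0+E_2\le C(1+K^2c)\varepsilon_0 .
\]
Choose $K$ large, and then $c$ small. Both inequalities improve by a factor of two, so by continuity they hold for all $T<T^*$. With \eqref{v1} we obtain
\[
\|\bar u(t)\|_{H^1}\les\eta e^{-\nu t},\qquad\|u_{\ne}(t)\|_{H^1}\les\nu^{-1/3}e^{-\gamma_0t/2}\varepsilon_0 .
\]
Thus $T^*=\infty$, and the theorem follows. \qed

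\section{Appendix}

\subsection{A singular integral}

\begin{Lemma}\label{lem:hilbert}
Let $\la\in\R$, let $\epsilon>0$ be arbitrary, and put $\rho=(|\la|+\epsilon)^{1/2}$. If $\|\varphi\|_1<\infty$ and $\phi\in\V$, then
\[
\Big|\int_0^1\frac{\varphi\bar\phi}{M\mp\ir\epsilon}\,r\rd r\Big|\les\frac{\|\varphi\|_1\|\phi\|_1}{N+l\rho}.
\]
The same holds on $(0,\infty)$, with no condition at $r=1$.
\end{Lemma}

\begin{proof}
Normalize both norms to $1$, and put $k_0=N+l\rho$. Take a cutoff $\vartheta$ equal to $1$ on $[\rho/4,4\rho]$ and supported in $[\rho/8,8\rho]$, with $|\vartheta'|\les\rho^{-1}$. Outside $[\rho/4,4\rho]$ we have $|M|+\epsilon\gtrsim r^2+\rho^2\gtrsim k_0^2\kappa^{-2}$. So the part with $1-\vartheta$ is $O(k_0^{-2})$.

Regard $g=\vartheta\varphi\bar\phi$ as a function of $y=r^2$, extended by zero. It belongs to $H^1(\R)$. By \eqref{sob},
\[
\|g\|_{L^2(\R)}\les\rho k_0^{-3/2},\qquad\|\pa_yg\|_{L^2(\R)}\les\rho^{-1}k_0^{-1/2}.
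\]
The Fourier transform of $(\la-y\mp\ir\epsilon)^{-1}$ is bounded uniformly in $\la$ and $\epsilon$. The remaining part is therefore
\[
\les\|\hat g\|_{L^1(\R)}\les\|g\|_{L^2(\R)}^{1/2}\|\pa_yg\|_{L^2(\R)}^{1/2}\les k_0^{-1}.\qedhere
\]
\end{proof}

\subsection{A Hardy type inequality and coercivity}
Let $n\ge1$, $\tilde r>0$, $\tilde\la\ge\tilde r^2$ and $g(\tilde r)=0$. After rescaling $(0,\tilde r)$ to $(0,1)$, \cite[Lemma 4.3]{CWZ} with $W=kg$ states that
\begin{equation}\label{hardy}
\int_0^{\tilde r}\frac{b|g|^2}{\tilde\la-r^2}\,r\rd r\le\frac1{n+1}\int_0^{\tilde r}|\cC g|^2r\rd r .
\end{equation}
The endpoint $\tilde\la=\tilde r^2$ follows by monotone convergence. In the next proof, the idea of subtracting the value near the critical point comes from \cite[Lemma 4.7]{CWZ}.

\begin{Lemma}\label{lem:ray}
Let $n\ge1$, $\la\in\R$, and let $\epsilon>0$ be arbitrary. For $\psi\in\V$,
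\[
\|\psi\|_1^2\les\big|\,\|\cC\psi\|^2-Q(\psi)\big|,\qquad\text{where}\quad Q(\psi)=\int\frac{b|\psi|^2}{M-\ir\epsilon}\,r\rd r .
\]
\end{Lemma}

\begin{proof}
Extend $\psi$ by zero, take all norms on $(0,\infty)$, and put $E=\|\cC\psi\|^2\asymp\|\psi\|_1^2$. If $\la\le0$, then $\re Q(\psi)\le0$ and we are done. If $n+l\rho$ exceeds a large absolute constant, Lemma \ref{lem:hilbert} gives $|Q(\psi)|\le E/2$. So assume $\la>0$ and $n+l\rho\les1$. Then $b\gtrsim1$ for $r\le\rho$. Since
\[
\im Q(\psi)=\int\frac{\epsilon\,b|\psi|^2}{M^2+\epsilon^2}\,r\rd r,
\]
there is $\tilde r$ with $\tilde r^2\in[\la+\epsilon/2,\la+\epsilon]$ and $|\psi(\tilde r)|^2\les\im Q(\psi)$.

Take a bump function $\zeta$ supported where $r\asymp\rho$, with $\zeta(\tilde r)=1$ and $\|\zeta\|_1\les1$. Put $g=\psi-\psi(\tilde r)\zeta$. Where $M>0$ we have $r<\tilde r$ and
\[
\frac M{M^2+\epsilon^2}\le\frac3{2(M+\epsilon)}.
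\]
So \eqref{hardy}, with $\tilde\la=\la+\epsilon$, gives $\re Q(g)\le\frac34\|\cC g\|^2$. By Lemma \ref{lem:hilbert} and \eqref{sob},
\[
\re Q(\psi)\le\tfrac34E+C|\psi(\tilde r)|E^{1/2}\le\tfrac78E+C\im Q(\psi).
\]
Hence $E\le8(E-\re Q(\psi))+C\im Q(\psi)\les|E-Q(\psi)|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} P.-O. \AA s\'en and G. Kreiss, {\it Resolvent bounds for pipe Poiseuille flow}, J. Fluid Mech. 568 (2006), 451--471.

\bibitem{BGM} J. Bedrossian, P. Germain and N. Masmoudi, {\it On the stability threshold for the 3D Couette flow in Sobolev regularity}, Ann. of Math. 185 (2017), 541--608.

\bibitem{BD} D. M. Burridge and P. G. Drazin, {\it Comments on ``Stability of pipe Poiseuille flow''}, Phys. Fluids 12 (1969), 264--265.

\bibitem{CDLZ} Q. Chen, S. Ding, Z. Lin and Z. Zhang, {\it Nonlinear stability for 3-D plane Poiseuille flow in a finite channel}, arXiv:2310.11694.

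\bibitem{CLWZ} Q. Chen, T. Li, D. Wei and Z. Zhang, {\it Transition threshold for the 2-D Couette flow in a finite channel}, Arch. Ration. Mech. Anal. 238 (2020), 125--183.

\bibitem{CWZ} Q. Chen, D. Wei and Z. Zhang, {\it Linear stability of pipe Poiseuille flow at high Reynolds number regime}, Comm. Pure Appl. Math. 76 (2023); arXiv:1910.14245.

\bibitem{CWZ2} Q. Chen, D. Wei and Z. Zhang, {\it Transition threshold for the 3D Couette flow in a finite channel}, Mem. Amer. Math. Soc. 296 (2024).

\bibitem{Her} I. H. Herron, {\it A unified solution of several classical hydrodynamic stability problems}, Quart. Appl. Math. 76 (2018), 1--17.

\bibitem{HJM} B. Hof, A. Juel and T. Mullin, {\it Scaling of the turbulence transition threshold in a pipe}, Phys. Rev. Lett. 91 (2003), 244502.

\bibitem{Mes} A. Meseguer, {\it Streak breakdown instability in pipe Poiseuille flow}, Phys. Fluids 15 (2003), 1203--1213.

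\bibitem{MT} A. Meseguer and L. N. Trefethen, {\it Linearized pipe flow to Reynolds number $10^7$}, J. Comput. Phys. 186 (2003), 178--197.

\bibitem{Soh} H. Sohr, {\it The Navier--Stokes Equations: An Elementary Functional Analytic Approach}, Birkh\"auser, 2001.

\bibitem{TTRD} L. N. Trefethen, A. E. Trefethen, S. C. Reddy and T. A. Driscoll, {\it Hydrodynamic stability without eigenvalues}, Science 261 (1993), 578--584.

\bibitem{WZ} D. Wei and Z. Zhang, {\it Transition threshold for the 3D Couette flow in Sobolev space}, Comm. Pure Appl. Math. 74 (2021), 2398--2479.

\end{thebibliography}

\end{document}
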